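\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
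\newcommand{\N}{\mathrm{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ACFA}{\mathrm{ACFA}^{+}}
\newcommand{\SP}{\mathrm{SP}}

\title{Square roots in prime fields with the standard additive character}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hrushovski proposed an axiomatisation of the limit theory of the prime fields $\F_p$ with the standard character $x\mapsto\exp(2\pi ix/p)$. Whether it is correct depends on how algebraic numbers are distributed modulo primes. We determine this distribution for every compositum $K$ of quadratic fields. The values of the standard character on a basis of $K/\Q$ are jointly equidistributed, with a power saving, even when Frobenius is prescribed in an abelian extension of $K$. In particular, the theorem of Duke, Friedlander, Iwaniec and T\'oth on roots of quadratic congruences to prime moduli extends to all irreducible polynomials whose Galois group has exponent $2$, and so to polynomials of arbitrarily large degree. We deduce Hrushovski's conjecture, and its analogue for $\ACFA$, for all sentences about square roots of rational numbers.
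\end{abstract}

\maketitle

\section{Introduction}

Ax's description of the theory of finite fields \cite{Ax} has two steps. The Lang--Weil bounds reduce every sentence to a statement about algebraic numbers, and the \v{C}ebotarev theorem shows that every consistent statement of this kind holds modulo infinitely many primes. Hrushovski \cite{Hr} carried out both steps for finite fields with an additive character, obtaining the continuous theory $\mathrm{PF}^{+}$.Ludwig \cite{Lud} added the Frobenius. He showed that the resulting theory $\ACFA$ is the characteristic $0$ limit theory of the structures $(\overline{\F}_q,\mathrm{Frob}_q,\Psi_q)$, and that its completions are determined by the automorphism and the character on $\overline{\Q}$. In both papers the second step uses the freedom to change the character, or to replace $p$ by a suitable power $q$.

No such freedom exists for the prime fields with their standard character $\Psi_p(x)=\exp(2\pi ix/p)$. Here the values of $\Psi_p$ on $\Q$ are tied to the action of Frobenius on roots of unity by a scheme of axioms $\SP$. Hrushovski conjectured that there are no further constraints \cite[Conjecture 5.2]{Hr}. The same question for $\ACFA$ is left open in \cite[Section 3.2]{Lud}, where it is described as out of reach. \textit{Which values can $\Psi_p$ take on algebraic numbers? To begin with, are the reductions of $\sqrt2$, $\sqrt3$, $\sqrt5,\dots$ modulo $p$ independent of one another?}

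These are questions about roots of polynomial congruences. Hooley \cite{H64} proved that the fractions $\nu/m$ with $f(\nu)\equiv0\pmod m$ are equidistributed when $f$ is irreducible of degree at least $2$ and $m$ runs over all integers. Kowalski and Soundararajan \cite{KS} proved a version in several dimensions, motivated by Hrushovski's conjecture. For prime moduli, Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{Toth} settled the quadratic case by means of automorphic forms. Higher degrees are recorded as open in \cite{KS}, and we know of no published case. In this article we answer both questions for all multiquadratic fields, that is, composita of quadratic fields. The conjecture for arbitrary number fields remains open.

\subsection*{Presentation of main results}
Let $\fp$ be a prime of degree one and norm $p$ in a number field $K$. If $\alpha\in K$ is integral at $\fp$, we write $\Psi_\fp(\alpha)$ for the value of $\Psi_p$ at the image of $\alpha$ in $\OO_K/\fp=\F_p$.

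\begin{theoremintro}[See Theorem \ref{thm:weyl}]\label{thmA}
Let $K$ be a multiquadratic field, $\alpha\in K\setminus\Q$, and $\chi$ a ray class character of $K$. There is $\delta>0$, depending only on $[K:\Q]$, such that
\[\sum_{\N\fp\le X,\ \deg\fp=1}\chi(\fp)\Psi_\fp(\alpha)\ll X^{1-\delta}.\]
\end{theoremintro}

The bound is uniform in $\alpha$ in a range that suffices to estimate the discrepancy.

\begin{theoremintro}[See Theorem \ref{thm:equi}]\label{thmB}
Let $1,\alpha_1,\dots,\alpha_{n-1}$ be a basis of a multiquadratic field $K$ over $\Q$. Let $\fp$ run over the primes of degree one and norm at most $X$ with a given Frobenius element in a given finite abelian extension of $K$. Then the points $(\Psi_\fp(\alpha_1),\dots,\Psi_\fp(\alpha_{n-1}))$ are equidistributed in $(S^1)^{n-1}$, with discrepancy $O(X^{-\delta})$ for some $\delta=\delta(n)>0$.
\end{theoremintro}

\begin{corollaryintro}[See Corollary \ref{cor:poly}]
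Let $f\in\Z[x]$ be irreducible of degree $n$ with Galois group of exponent $2$. As $p$ runs over the primes and $\nu$ over the roots of $f$ modulo $p$, the points $(\nu/p,\nu^2/p,\dots,\nu^{n-1}/p)$ are equidistributed modulo $1$.

If $d_1,\dots,d_r\in\Z$ are independent in $\Q^\times/\Q^{\times2}$, then the points $(\nu_1/p,\dots,\nu_r/p)$ with $\nu_i^2\equiv d_i\pmod p$ are equidistributed modulo $1$.
\end{corollaryintro}

The first new examples are $x^4+1$ and $x^4-10x^2+1$. To state the model-theoretic consequence, let $\Q^{(2)}$ denote the compositum of all quadratic fields. The axioms $\SP$ are recalled in Definition \ref{def:SP}.

\begin{theoremintro}[See Theorem \ref{thm:model}]
Let $(\mathcal M,\sigma,\Psi)\models\ACFA+\SP$. Let $L\subseteq\mathcal M$ be a Galois extension of $\Q$, possibly infinite, with $L\cap\mathrm{Fix}(\sigma)\subseteq\Q^{(2)}$. Then $(L,\sigma,\Psi)$ embeds into an ultraproduct of the structures $(\overline{\F}_p,\mathrm{Frob}_p,\Psi_p)$. In particular this holds for $L=\Q^{(2)}$.
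\end{theoremintro}

The proof of Theorem \ref{thmA} uses no automorphic forms. We parametrise ideals by algebraic integers and let these move along lines. On a line, the character becomes a short exponential sum whose modulus is essentially the discriminant of the line. Such a sum can be estimated by the $q$-analogue of van der Corput's method if the modulus has only small prime factors.

This starting point goes back to Hooley \cite{H78} and Heath-Brown \cite{HB01}, who used it to find large prime factors of $x^3+2$. It was developed for quartic polynomials by Dartyge \cite{Dar}, de la Bret\`eche \cite{Bre} and Dartyge and Maynard \cite{DM}, and recently for all monic cubics by Ermoshin \cite{Erm}. The factorisation of the modulus for the Klein four group in \cite{Dar,Bre} is the closest precedent for our work. In these papers one may choose a convenient set of ideals. A sum over primes leaves no such choice, and we need two further arguments.

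The first concerns bilinear sums. There the large part of the modulus contributes a phase which stays in a group of polynomial size, and a high moment removes it. High moments of sums of reciprocals are familiar from the work of Karatsuba \cite{Kar}.

The second shows that lines with smooth discriminant cover the ideals evenly, with a power saving. The discriminant is a product of bilinear forms, and we make all of them smooth at once by inserting one prime factor at a time. Each insertion is justified by the box inequality of Gowers \cite{Gow}, used in the manner of the generalised von Neumann theorem of Green and Tao \cite{GT}. This is the step that needs a Galois group of exponent $2$.

\subsection*{Structure of the article}
Section \ref{sec:prelim} fixes the notation. In Section \ref{sec:line} we compute the character along a line, and in Section \ref{sec:bilinear} we estimate bilinear sums. The covering by lines with smooth discriminant is constructed in Section \ref{sec:cover} and applied in Section \ref{sec:free}. The main results are deduced in Section \ref{sec:main}, and Section \ref{sec:remarks} discusses the limits of the method. The appendix contains the proof of the version of van der Corput's method that we use.

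\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

\begin{notation}
We write $e(x)=\exp(2\pi ix)$ and $[T]=\{1,\dots,\lfloor T\rfloor\}$, and $\E$ for the average over a finite set. For $x\in\Q_p$, let $\{x\}_p\in\Z[1/p]/\Z$ be its principal part. Thus $x\equiv\sum_p\{x\}_p\pmod1$ for $x\in\Q$.

We fix a multiquadratic field $K\subseteq\mathbb C$ of degree $n\ge2$, with ring of integers $\OO$ and Galois group $G$. Every $\sigma\in G$ is its own inverse. We write $\N$ for the absolute value of the norm from $K$ to $\Q$, and $\N_E$ for that from a subfield $E$. For $x\in K$, let $\|x\|=\max_\sigma|\sigma x|$. We call $x$ \textit{balanced} if $|\sigma x|\asymp\|x\|$ for all $\sigma$.
\end{notation}

\begin{convention}\label{conv}
We fix a ray class character $\chi$ of $K$, with finite modulus $\ff$, and an integer $D\ge1$. We also fix integral ideals $\fc$, coprime to $\ff$, that represent the narrow ideal classes. Let $\Delta$ be a positive integer divisible by $D$, by $\N\ff$, by the discriminant of $K$ and by all the $\N\fc$.

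The parameter $X$ is large, and
\[\alpha\in D^{-1}\OO\setminus\Q,\qquad\|\alpha\|\le X^\tau.\]
Here $0<\tau\le1/(50n^2)$ will be chosen in Section \ref{sec:free} in terms of $n$ alone. Implied constants may depend on $K$, $\chi$, $D$ and on fixed exponents, but not on $\alpha$. The letter $c$ denotes a positive exponent, not always the same, which depends only on $n$ and on the exponents fixed before.

We choose $\sigma_0\in G$ with $\sigma_0\alpha\ne\alpha$ and put $A=\N(D\alpha-D\sigma_0\alpha)$. This is a positive integer, at most $X$.
\end{convention}

\begin{definition}
An ideal $\fn\subseteq\OO$ is \textit{admissible} if it is coprime to $\Delta$ and to $\sigma\fn$ for all $\sigma\ne1$. In that case $\OO/\fn\cong\Z/\N\fn\,\Z$, and we put $\Psi_\fn(\alpha)=e(\nu/\N\fn)$, where $\nu\in\Z$ is congruent to $\alpha$ modulo $\fn$. If $\fn$ is not admissible, we put $\Psi_\fn(\alpha)=0$.
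\end{definition}

For primes of degree one not dividing $\Delta$, this agrees with the notation of the introduction.

\subsection{Some facts around ideals and exponential sums}

\begin{fact}\label{fact:ideals}(See Chapters V, VI, VIII and XV of \cite{Lang}.)
\begin{enumerate}[(1)]
\item Every principal ideal of a subfield of $K$ has a balanced generator.
\item There is a cone $\mathcal F\subseteq K\otimes\mathbb R$ of totally positive balanced points with the following properties. The map $\mu\mapsto\mu\fc^{-1}$ sends $\fc\cap\mathcal F$ onto the integral ideals in the narrow class of $\fc^{-1}$, with fibres of constant finite size. The boundary of $\{x\in\mathcal F:\N x\le1\}$ is Lipschitz parametrisable.
\item For large $Z$, there are $\gg Z/\log Z$ primes in $(Z,2Z]$ which split in $K$ into $n$ principal prime ideals.
\end{enumerate}
\end{fact}

Part (3) is the \v{C}ebotarev theorem for the Hilbert class field of $K$. We will also use freely that there are $O(Z)$ ideals of norm at most $Z$, and the divisor bound. Together with the unit theorem, the latter shows that a nonzero $x\in\OO$ with $\|x\|\le X^{O(1)}$ has at most $X^{o(1)}$ divisors $y\in\OO$ with $\|y\|\le X^{O(1)}$.

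\begin{fact}\label{fact:box}(Box inequality; see \cite{Gow} or Appendix B of \cite{GT}.)
Let $s\ge1$ and let $F,F_1,\dots,F_s$ be complex functions of $h=(h_1,\dots,h_s)$ on a product of finite sets. Suppose that $|F_l|\le1$ and that $F_l$ does not depend on $h_l$. Then
\[\Big|\E_hF(h)\prod_lF_l(h)\Big|^{2^s}\le\E_{h^0,h^1}\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}F(h^\epsilon),\]
where $h^\epsilon=(h_1^{\epsilon_1},\dots,h_s^{\epsilon_s})$ and $\mathcal C$ is complex conjugation. In particular, the right-hand side is nonnegative.
\end{fact}

\begin{definition}
A function $\varphi:\Z/p\Z\to\mathbb C$ with $|\varphi|\le1$ is of \textit{Kloosterman type} if, outside a set of at most $5n^2$ residues, it equals $e(R(t)/p)$. Here $R=\sum_ic_i/(t-r_i)\in\F_p(t)$ is required to be nonzero and to have at most $5n^2$ terms.
\end{definition}

\begin{lemma}\label{lem:vdc}
Let $s\ge1$, let $m$ be squarefree, and let $\varphi=\prod_{p\mid m}\varphi_p$ with each $\varphi_p$ of Kloosterman type. For $1\le l\le s$, let $\psi_l$ be bounded by $1$ and have a period $q_l$ which is coprime to $m$ and satisfies $mq_l\le T^{1/2}$. Then
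\[\E_{t\in[T]}\,\varphi(t)\psi_1(t)\cdots\psi_s(t)\ll_sT^{-1/2}+m^{-2^{-s-2}}.\]
\end{lemma}

This is a form of the $q$-analogue of van der Corput's method (compare \cite{HB01}). We prove it in the appendix.

\section{The character along a line}\label{sec:line}

Fix $1\le j\le5n$, an admissible ideal $\fd$ of norm $d$, and class representatives $\fc_1,\dots,\fc_j$. For $\mu\in\OO^j$ with totally positive entries, put
\begin{equation}\label{eq:f}
f(\mu)=\Psi_\fn(\alpha),\qquad\fn=\fd\prod_a\mu_a\fc_a^{-1},
\end{equation}
if $\mu_a\in\fc_a$ for all $a$, and $f(\mu)=0$ otherwise. We will factor $t\mapsto f(\mu+t\gamma)$ into periodic functions.

\begin{notation}
Let $\Omega=\{1,\dots,j\}\times G$. For $\omega=(a,\sigma)$, write $\mu_\omega=\sigma\mu_a$, $\gamma_\omega=\sigma\gamma_a$ and $\alpha_\omega=\sigma\alpha$. Put
\[[\omega,\omega']=\mu_{\omega'}\gamma_\omega-\mu_\omega\gamma_{\omega'}.\]
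We assume that $\mu,\gamma\in\OO^j$, that all $\gamma_a\ne0$, and that $[\omega,\omega']\ne0$ whenever $\omega\ne\omega'$. Then $\mu_\omega(t):=\mu_\omega+t\gamma_\omega$ has no integer zero.

Let $q_0$ be a positive integer divisible by $\prod_{\omega'\ne\omega}[\omega,\omega']$ for every $\omega$, and put
\[q=\Delta^3dq_0,\qquad\varrho=\frac{\N(\fc_1\cdots\fc_j)}{d},\qquad\lambda_\omega=\frac{\gamma_\omega^{jn-1}}{\prod_{\omega'\ne\omega}[\omega,\omega']}.\]
\end{notation}

The polynomial $F(t)=\prod_\omega\mu_\omega(t)$ has integer coefficients, and partial fractions give
\begin{equation}\label{eq:pf}
\frac1{F(t)}=\sum_\omega\frac{\lambda_\omega}{\mu_\omega(t)}.
\end{equation}
By Galois invariance, the following number is rational:
\begin{equation}\label{eq:r}
r(t)=\varrho\sum_\omega\frac{\alpha_\omega\lambda_\omega}{\mu_\omega(t)}.
\end{equation}

\begin{definition}\label{def:local}
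For each prime $p$ choose a prime $\fP\mid p$ of $K$. Let $v$ be the valuation at $\fP$, with $v(p)=1$.
\begin{itemize}
\item If $p\nmid\Delta$, let $S_p(t)$ be the set of $\sigma\in G$ such that $v(\sigma\fd)>0$ or $v(\mu_{(a,\sigma)}(t))>0$ for some $a$. We call $t$ \textit{$p$-admissible} if $|S_p(t)|\le1$.
\item If $p\mid\Delta$, put $S_p(t)=\emptyset$. We call $t$ \textit{$p$-admissible} if, for every $a$, the element $\mu_a+t\gamma_a$ has the same valuation as $\fc_a$ at each prime above $p$.
\end{itemize}
For $p$-admissible $t$, let $\beta=\sigma\alpha$ if $S_p(t)=\{\sigma\}$ and $\beta=0$ if $S_p(t)=\emptyset$. Put
\begin{equation}\label{eq:z}
z_p(t)=\frac{\varrho\beta}{F(t)}-r(t)=\varrho\sum_\omega\frac{(\beta-\alpha_\omega)\lambda_\omega}{\mu_\omega(t)},\qquad\varphi_p(t)=e(\{z_p(t)\}_p).
\end{equation}
For all other $t$, put $\varphi_p(t)=0$.
\end{definition}

The set $S_p(t)$ is stable under the decomposition group of $\fP$. If it is a singleton, we therefore have $K_\fP=\Q_p$. So $z_p(t)\in\Q_p$ in both cases.

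\begin{lemma}\label{lem:line}
With this notation, the following hold.
\begin{enumerate}[(1)]
\item If the entries of $\mu+t\gamma$ are totally positive, then $f(\mu+t\gamma)=e(r(t))\prod_{p\mid q}\varphi_p(t)$.
\item Let $p\mid q$ and $k=v(q)$. Then $z_p(t)\in p^{-k}\Z_p$, and $\varphi_p$ has period $p^k$. For fixed $\alpha$, $\fd$ and $\fc_a$, the function $\varphi_p$ is determined by $k$ and by the residues of $\mu$ and $\gamma$ modulo $p^{2k}$.
\item Suppose that $p$ splits completely and that $p\nmid\Delta A\,\N(\gamma_1\cdots\gamma_j)$. Then $\varphi_p$ has period $p$ and is of Kloosterman type in each of the following cases.
\begin{enumerate}[(a)]
\item $v(d)=1$ and $p\nmid q_0$.
\item $p\nmid d$, and $v([\omega,\omega'])=0$ for all unordered pairs but one. The exceptional pair has the form $\{(1,\sigma),(1,\sigma\sigma_0)\}$, and its bracket has valuation $1$.
\end{enumerate}
\end{enumerate}
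\end{lemma}

\begin{proof}
Let $t$ be $p$-admissible. If $p\nmid\Delta$ and $v(\mu_\omega(t))>0$, then $\beta=\alpha_\omega$, so the term of $\omega$ in \eqref{eq:z} vanishes. If $p\mid\Delta$, then $v(\mu_\omega(t))\le v(\Delta)$. Hence every nonzero term of \eqref{eq:z} has the form $P/(B\mu_\omega(t))$, where
\[P=\Delta(\beta-\alpha_\omega)\N(\fc_1\cdots\fc_j)\gamma_\omega^{jn-1}\in\OO,\qquad B=\Delta d\prod_{\omega'\ne\omega}[\omega,\omega'],\]
and
\[v(B)+2v(\mu_\omega(t))\le v(q).\]
If $p\mid q$, then $p$-admissibility and $\beta$ depend only on $\mu+t\gamma$ modulo $p^k$. The three assertions of (2) follow by estimating these terms and their differences.

If $p\nmid q$, no two of the $\mu_\omega(t)$ vanish modulo $\fP$, as their bracket would vanish too. So every $t$ is $p$-admissible, and $z_p(t)\in\Z_p$.

For (1), note that $f(\mu+t\gamma)\ne0$ if and only if $t$ is $p$-admissible for all $p$. Suppose this holds, and let $\fn$ be the ideal attached to $\mu+t\gamma$ in \eqref{eq:f}. Then $1/\N\fn=\varrho/F(t)$. Let $\nu\equiv\alpha\pmod\fn$.

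If $S_p(t)=\{\sigma\}$, then $\nu\equiv\sigma\alpha\pmod{\sigma\fn}$ and $v(\sigma\fn)=v(\N\fn)$. If $S_p(t)$ is empty, then $p\nmid\N\fn$. In both cases $\{\nu/\N\fn\}_p=\{\varrho\beta/F(t)\}_p$. Summing over $p$ gives
\[\frac{\nu}{\N\fn}\equiv r(t)+\sum_p\{z_p(t)\}_p\pmod1,\]
which proves (1).

In both cases of (3) we have $v(B)\le1$, so the period is $p$. We may disregard the at most $jn$ residues with $p\mid F(t)$.

In case (a), $S_p(t)=\{\sigma\}$ is then constant. The $\lambda_\omega$ are units, the zeros of the $\mu_\omega(t)$ are distinct modulo $\fP$, and $v(\varrho)=-1$. For $\omega=(1,\sigma\sigma_0)$, the number $\beta-\alpha_\omega=\sigma(\alpha-\sigma_0\alpha)$ is a unit. So $pz_p(t)$ reduces to a nonzero sum of simple fractions.

In case (b) we have $\beta=0$. Let $\{\omega,\omega'\}$ be the exceptional pair. The left-hand side of \eqref{eq:pf} is integral, and so are all terms on the right except those of $\omega$ and $\omega'$. Therefore
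\[z_p(t)\equiv-\varrho(\alpha_\omega-\alpha_{\omega'})\lambda_\omega/\mu_\omega(t)\pmod{\Z_p}.\]
Here $v(\lambda_\omega)=-1$ and the other factors are units.
\end{proof}

\section{Bilinear sums}\label{sec:bilinear}

We write $\N\fm\sim M$ for $M<\N\fm\le2M$.

\begin{proposition}\label{prop:II}
Let $\delta>0$. Suppose that $X^\delta\le L\le X^{1/(5n)}$ and $X^{5/6}\le M\le X$. There is $c=c(n,\delta)>0$ such that, for all coefficients $|b_\fl|\le1$,
\[\sum_{\N\fm\sim M}\Big|\sum_{\N\fl\sim L}b_\fl\Psi_{\fl\fm}(\alpha)\Big|\ll LMX^{-c}.\]
\end{proposition}

\begin{proof}
We may assume that $\fl$ is admissible, and that $\fm=\mu\fc^{-1}$ with $\fc$ fixed and $\mu\in\mathcal F$. Put $T=\lfloor M^{1/n}\rfloor$. The elements $\mu$ are covered by $O(T^{n-1})$ segments $\eta+[T]$ with $\eta\in\OO$ and $\|\eta\|\ll T$.

Only $O(T^{n-1})$ of the $\mu$ have two conjugates at distance less than $1$. We discard the segments containing them and fix one of the others. On it we apply Lemma \ref{lem:line} to the line $\eta+t$, with $j=1$, $\gamma=1$, $\fd=\fl$ and
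\[q_0=A\prod_{\sigma\ne1}\N(\eta-\sigma\eta)\ll X^n.\]
We have $|\lambda_\omega|\le1$. Hence $r(t)\ll\|\alpha\|/T\ll X^{-c}$ whenever $\eta+t$ is one of our $\mu$, and we may drop the factor $e(r(t))$.

Write $\fl=\fl_0\fl_1$, where $\fl_1$ is the product of the primes that divide $\fl$ exactly once and do not divide $q_0$. Each $\fl_0$ is the product of a powerful ideal and a squarefree divisor of $q_0$, so
\[\sum_{\fl_0}(\N\fl_0)^{-2/3}\le X^{o(1)}.\]
Consequently the $\fl$ with $\N\fl_0>L^{1/2}$ number at most $L^{5/6}X^{o(1)}$, and we discard them.

Fix $\fl_0$, and put $L_1=L/\N\fl_0\ge X^{\delta/2}$ and $q_1=\Delta^3q_0\N\fl_0\ll X^{n+1}$. The norm $\ell=\N\fl_1\sim L_1$ is squarefree and coprime to $q_1$.

For $p\mid q_1$, the notion of $p$-admissibility does not depend on $\fl_1$, and neither does $\ell z_p(t)$. So there is a function $U:[T]\to\Z/q_1\Z$, independent of $\fl_1$, such that $\prod_{p\mid q_1}\varphi_p(t)$ either vanishes for all $\fl_1$ or equals $e(\bar\ell\,U(t)/q_1)$. Here $\bar\ell$ is the inverse of $\ell$ modulo $q_1$.

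Put $\Phi_{\fl_1}=\prod_{p\mid\ell}\varphi_p$. Its factors are of Kloosterman type by Lemma \ref{lem:line}(3a). Since $\sum1/\N\fl_0\le X^{o(1)}$, it suffices to prove that
\[\Sigma:=\E_{t\in[T]}\Big|\sum_{\fl_1}b_{\fl_0\fl_1}e\big(\bar\ell\,U(t)/q_1\big)\Phi_{\fl_1}(t)\Big|\ll L_1^{1-c}.\]

Let $k$ be an integer with $k\delta/8\ge n+2$. We apply H\"older's inequality and expand the $k$-th power into a sum over $k$-tuples $\mathbf l$ of ideals $\fl_1$. Let $b_{\mathbf l}$ and $\Phi_{\mathbf l}$ be the corresponding products. For $y\in\Z/q_1\Z$, let $\mathcal L_y$ be the set of tuples for which the sum of the $\bar\ell$ equals $y$. The factor involving $U(t)$ is constant on $\mathcal L_y$. Hence
\begin{equation}\label{eq:holder}
\Sigma^k\le\sum_y\E_t\Big|\sum_{\mathbf l\in\mathcal L_y}b_{\mathbf l}\Phi_{\mathbf l}(t)\Big|\le\sum_y\Big(\sum_{\mathbf l,\mathbf l'\in\mathcal L_y}\big|\E_t\Phi_{\mathbf l}(t)\overline{\Phi_{\mathbf l'}(t)}\big|\Big)^{1/2}.
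\end{equation}

Call a pair $(\mathbf l,\mathbf l')$ \textit{good} if one of its $2k$ norms has a divisor $m\ge L_1^{1/2}$ that is coprime to all the other norms. All periods are at most $2L$, and $4L^2\le T^{1/2}$. So Lemma \ref{lem:vdc} bounds the average over $t$ by $O(L_1^{-c})$ for good pairs.

If a pair is not good, the product of its norms is at most $(2L_1)^{2k}$, and it is a powerful number times an integer $a\le L_1^k$. There are
\[\ll\sum_{a\le L_1^k}\big(L_1^{2k}/a\big)^{1/2}\ll L_1^{3k/2}\]
such products, and each arises from at most $X^{o(1)}$ pairs.

We have $\sum_y|\mathcal L_y|\ll L_1^k$. Applying Cauchy--Schwarz over $y$ to the pairs that are not good, we obtain from \eqref{eq:holder}
\[\Sigma^k\ll L_1^{k-c/2}+\big(q_1L_1^{3k/2}X^{o(1)}\big)^{1/2}.\]
By the choice of $k$, the second term is $O(L_1^kX^{-1})$.
\end{proof}

\section{Lines with smooth discriminant}\label{sec:cover}

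Fix $1\le j\le5n$ and real numbers $Y_a\ge X^{1/(5n^2)}$, for $1\le a\le j$, with $M:=\prod_aY_a^n\le X$. The aim of this section is Proposition \ref{prop:cover}. It expresses the sum of an arbitrary bounded function over a box in $\OO^j$ in terms of its sums along lines whose brackets are nearly smooth.

\begin{notation}\label{not:par}
Put $s=25n^3+2$ and $s'=2^s-1$, and let
\[T=\lfloor X^\tau\rfloor,\qquad R=T^2,\qquad U=T^{1/2},\qquad L=T^{2^{-s'-3}},\qquad H=L^{1/(2n)}.\]
Note that $Y_a\ge T^{10}$.

Let $\cB=\{\mu\in\OO^j:\|\mu_a\|\le C_0Y_a\text{ for all }a\}$, where $C_0$ is a large constant. Thus $|\cB|\asymp M$.

Let $\Gamma$ be the set of all $\gamma\in\OO^j$ whose entries are balanced, satisfy $\|\gamma_a\|\asymp Y_a/T$, and have pairwise distinct prime norms. With suitable implied constants, Fact \ref{fact:ideals} gives $|\Gamma|\gg MT^{-jn}(\log X)^{-j}$.
\end{notation}

\subsection{The forms}
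For each $\sigma\ne1$, fix a nonzero $\rho_\sigma\in\OO$ with $\sigma\rho_\sigma=-\rho_\sigma$. Let $I$ be the set of triples $i=(a,b,\sigma)$ such that either $a<b$, or $a=b$ and $\sigma\ne1$. Then $|I|\le25n^3$.

If $a<b$, put $E_i=K$ and $\rho_i=1$. If $a=b$, put $E_i=K^\sigma$ and $\rho_i=\rho_\sigma$. Let $n_i=[E_i:\Q]$ and $V_i=Y_aY_b/T$. For $\mu,\gamma,\kappa\in\OO^j$ define
\[x_i(\mu,\gamma)=\rho_i(\mu_a\,\sigma\gamma_b-\gamma_a\,\sigma\mu_b),\qquad g_i(\gamma)=\gamma_a\,\sigma\gamma_b,\qquad c_i(\kappa)=\rho_i(\kappa_a-\sigma\kappa_b).\]
All three lie in $\OO_{E_i}$, because $\sigma^2=1$. On $\cB\times\Gamma$ we have $\|x_i\|\ll V_i$ and $\|g_i\|\ll V_i/T$. Multiplying tuples coordinatewise, we get
\begin{equation}\label{eq:shift}
x_i(\mu+\kappa\gamma,\gamma)=x_i(\mu,\gamma)+g_i(\gamma)c_i(\kappa).
\end{equation}
Every bracket $[\omega,\omega']$ is, up to sign, a conjugate of some $x_i/\rho_i$. For fixed $\omega$, different $\omega'$ give different $i$.

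\begin{lemma}\label{lem:forms}
Let $i\in I$.
\begin{enumerate}[(1)]
\item For each $\gamma\in\Gamma$, any given value of $x_i(\mu,\gamma)$ is taken by a proportion $O(V_i^{-n_i})$ of the $\mu\in\cB$.
\item Any given value of $g_i(\gamma)$ is taken by a proportion at most $X^{o(1)}(V_i/T)^{-n_i}$ of the $\gamma\in\Gamma$.
\item For each $i'\ne i$ there is $\kappa\in\OO^j$ with $c_{i'}(\kappa)=0$ and $c_i(\kappa)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $i=(a,b,\sigma)$. The elements $\gamma_a$ and $\sigma\gamma_b$ are coprime. So if $\mu$ is the difference of two solutions in (1), then $\mu_a=k\gamma_a$ and $\sigma\mu_b=k\,\sigma\gamma_b$ for some $k\in\OO$ with $\|k\|\ll T$. If $a=b$, we moreover have $k=\sigma k$. This leaves $O(T^{n_i})$ choices for $(\mu_a,\mu_b)$, out of $\asymp(Y_aY_b)^{n_i}$, which proves (1).

For (2), the value of $g_i$ leaves at most $X^{o(1)}$ choices for $(\gamma_a,\gamma_b)$ by the divisor bound. The number of all choices is at least $X^{-o(1)}(Y_aY_b/T^2)^{n_i}$.

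For (3), let $i'=(a',b',\sigma')$. It is enough to find $\kappa\in K^j$. If $a$ or $b$ lies outside $\{a',b'\}$, take $\kappa$ supported on that coordinate. Otherwise we are in one of three cases.
\begin{itemize}
\item $a=b$ and $a'<b'$. On the kernel of $c_{i'}$, the coordinate $\kappa_a$ ranges over all of $K$.
\item $a=a'<b=b'$. Then $\sigma\ne\sigma'$, and we choose $\kappa_a=\sigma'\kappa_b\ne\sigma\kappa_b$.
\item $a=b=a'=b'$. Then $\sigma$ and $\sigma'$ are distinct involutions, and we choose $\kappa_a\in K^{\sigma'}\setminus K^\sigma$.\qedhere
\end{itemize}
\end{proof}

\subsection{The weights}
Let $k_i$ be the largest integer with $L^{k_i}\le(V_i/R)^{n_i}$. It is bounded in terms of $n$ and $\tau$. Let $d\le X$ be a given positive integer; later it will be $\N\fd$.

For $i\in I$ and $1\le m\le k_i$, choose a set $\cP_{i,m}$ of $\gg L/\log L$ balanced prime elements of $\OO_{E_i}$, subject to the following conditions. The norms $\N_{E_i}\pi$ are primes in $(L,2L]$ that split completely in $K$ and do not divide $\Delta Ad$. They are pairwise distinct, also for different $(i,m)$. Such sets exist by Fact \ref{fact:ideals}, on taking norms from $K$ to $E_i$.

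\begin{definition}
For $0\le m\le k_i$ and nonzero $x\in\OO_{E_i}$, put
\[w_{i,m}(x)=\E_{\pi_1\in\cP_{i,1}}\cdots\E_{\pi_m\in\cP_{i,m}}\N_{E_i}(\pi_1\cdots\pi_m)\,1_{\pi_1\cdots\pi_m\mid x},\]
and put $w_{i,m}(0)=0$. Finally, let
\[w(\mu,\gamma)=\prod_{i\in I}w_{i,k_i}(x_i(\mu,\gamma)).\]
\end{definition}

A nonzero $x$ with $\|x\|\ll V_i$ has $O(1)$ prime factors in these sets. Hence $0\le w_{i,m}(x)\le X^{o(1)}$ for all $x$ of that size. If $w(\mu,\gamma)\ne0$, every $x_i$ is a product of primes of norm about $L$ and a cofactor of norm $O(R^{n_i}L)$.

The next lemma says that inserting one more prime is invisible to linear patterns. We fix $i$ and $m\ge1$, drop the index $i$ from $E_i$, $V_i$ and $n_i$ (writing $n'$ for $n_i$), and put $B(Z)=\{z\in\OO_E:\|z\|\le Z\}$.

\begin{lemma}\label{lem:pattern}
Let $F=w_{i,m}-w_{i,m-1}$. Let $k_0,\dots,k_{s'}\in\OO_E$ satisfy $\|k_l\|\ll H$, and $k_l\ne k_0$ for $l\ge1$. Then for every constant $C\ge1$,
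\[\E_{x\in B(CV)}\E_{g\in B(CV/T)}\prod_{l=0}^{s'}F(x+gk_l)\ll L^{-c}.\]
\end{lemma}

\begin{proof}
Translating $x$ by $-gk_0$ costs at most $X^{o(1)}H/T$, so we may assume that $k_0=0$. For $x\ne0$ we have
\[F(x)=\E_\theta\,\N_E(\theta)1_{\theta\mid x}\,a(x/\theta),\qquad a=\E_{\pi\in\cP_{i,m}}a_\pi,\qquad a_\pi(y)=\N_E(\pi)1_{\pi\mid y}-1,\]
where $\theta$ runs over the products $\pi_1\cdots\pi_{m-1}$. Each $\theta$ is balanced and has $\|\theta\|\ll V/R$. Also $|a|\le2L$.

We insert this formula for the factor $F(x)$ and write $x=\theta y$. Then $y$ runs over the $\asymp|B(CV)|/\N_E\theta$ lattice points of a convex body that contains a ball of radius $\gg R$. The point $y=0$ is negligible. So it suffices to bound, for each $\theta$,
\[\E_{y,g}\,a(y)\prod_{l=1}^{s'}F(\theta y+gk_l).\]

We replace $(y,g)$ by $(y-\sum_lk_lu_l,\ g+\theta\sum_lu_l)$ and average over $u_1,\dots,u_{s'}\in B(U)$. This costs at most
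\[X^{o(1)}L\,(HU/R+TU/R)\ll L^{-1}.\]
The argument of the $l$-th factor becomes $\theta y+gk_l+\theta\sum_{l'}u_{l'}(k_l-k_{l'})$. It has size $O(V)$ and does not depend on $u_l$. By Fact \ref{fact:box}, it is now enough to show that, for every $y$,
\begin{equation}\label{eq:anorm}
\E_{u^0,u^1}\prod_{\epsilon\in\{0,1\}^{s'}}a\Big(y-\sum_lk_lu_l^{\epsilon_l}\Big)\ll X^{o(1)}L^{-1}.
\end{equation}

We expand each factor $a$, which attaches a prime $\pi_\epsilon$ to each vertex $\epsilon$. For a fixed choice of primes, the product is bounded by $(2L)^{2^{s'}}$, and it has a period at most $(2L)^{2^{s'}}$ in the variables $u$. Since $U=L^{2^{s'+2}}$, we may replace its average by the average over a full period, with an error $O(L^{-1})$. By the Chinese remainder theorem, the full average is a product over the distinct primes $\pi$ that occur.

We have $0<\N_Ek_l\ll L^{1/2}$, so each $k_l$ is a unit modulo $\pi$. Hence the arguments at any two different vertices are independent and uniformly distributed modulo $\pi$. A prime that occurs at exactly one vertex therefore contributes the factor $0$. A prime that occurs at $b\ge2$ vertices contributes $O(L^{b-2})$.

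The probability that $b$ given vertices receive the same prime is $O((\log L/L)^{b-1})$. Summing over the partitions of the set of vertices gives \eqref{eq:anorm}.
\end{proof}

We identify $\OO^j$ with $\Z^{jn}$ by means of an integral basis.

\begin{lemma}\label{lem:uniform}
Uniformly for $\xi\in(\mathbb R/\Z)^{jn}$,
\[\E_{\gamma\in\Gamma}\big|\E_{\mu\in\cB}\,e(\xi\cdot\mu)(w(\mu,\gamma)-1)\big|\ll L^{-c}.\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:forms}(1), the product of the $w_{i,0}(x_i)$ equals $1$ for all but a proportion $O(1/T)$ of the $\mu$. By telescoping, it thus suffices to bound
\[\Sigma=\E_\gamma\Big|\E_\mu\,e(\xi\cdot\mu)F(x_i(\mu,\gamma))\prod_{i'\ne i}F_{i'}(x_{i'}(\mu,\gamma))\Big|,\]
where $F$ is as in Lemma \ref{lem:pattern} and each $F_{i'}$ is one of the weights $w_{i',m'}$.

By Lemma \ref{lem:forms}(3), we can fix $\kappa_1,\dots,\kappa_s\in\OO^j$ such that all $c_i(\kappa_l)\ne0$, and such that each $c_{i'}$ with $i'\ne i$ vanishes on some $\kappa_l$. We replace $\mu$ by $\mu+\sum_lh_l\kappa_l\gamma$ and average over $h\in[H]^s$. This costs at most $X^{o(1)}H/T$.

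By \eqref{eq:shift}, each factor $F_{i'}$ is now independent of some $h_l$. The exponential is a product of functions of a single $h_l$ each. So Fact \ref{fact:box} and H\"older's inequality give
\[\Sigma^{2^s}\le X^{o(1)}\Big(\E_{\gamma,\mu}\,\mathcal N\big(x_i(\mu,\gamma),g_i(\gamma)\big)+H/T\Big),\]
where
\[\mathcal N(x,g)=\E_{h^0,h^1}\prod_{\epsilon\in\{0,1\}^s}F(x+gk_\epsilon),\qquad k_\epsilon=\sum_lh_l^{\epsilon_l}c_i(\kappa_l).\]

The function $\mathcal N$ is nonnegative. By Lemma \ref{lem:forms}(1) and (2), we may therefore replace the distribution of $(x_i,g_i)$ by the uniform distribution on $B(CV)\times B(CV/T)$, at the price of a factor $X^{o(1)}$. For all but a proportion $O(1/H)$ of the pairs $(h^0,h^1)$, the $k_\epsilon$ are distinct, and Lemma \ref{lem:pattern} applies.
\end{proof}

\subsection{The covering}

\begin{proposition}\label{prop:cover}
Let $\phi:\OO^j\to\mathbb C$ be bounded by $1$ and supported where $\|\mu_a\|\le C_1Y_a$ for all $a$. If $C_0$ is large enough in terms of $C_1$, then
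\[\sum_\mu\phi(\mu)=\E_{\gamma\in\Gamma}\sum_{\mu\in\cB}w(\mu,\gamma)\,\E_{t\in[T]}\phi(\mu+t\gamma)+O(MX^{-c}).\]
\end{proposition}

\begin{proof}
Write $\phi_\gamma(\mu)=\E_t\phi(\mu+t\gamma)$. This function is supported in $\cB$ and has the same sum as $\phi$. So we have to bound $\E_\gamma\sum_{\mu\in\cB}(w-1)\phi_\gamma$. By Fourier inversion,
\[\phi_\gamma(\mu)=\int\widehat\phi(\xi)\,\Theta(\xi\cdot\gamma)\,e(\xi\cdot\mu)\,d\xi,\qquad\Theta(y)=\E_{t\in[T]}e(ty).\]

Let $\Gamma'\supseteq\Gamma$ be a coordinate box with sides $\asymp Y_a/T$, so that $|\Gamma'|\le X^{o(1)}|\Gamma|$. Let $\eta=L^{-c'}$ with $c'>0$ small, and put
\[\mathfrak M=\{\xi:\E_{\gamma\in\Gamma'}|\Theta(\xi\cdot\gamma)|^2>\eta\}.\]
By Cauchy--Schwarz and Parseval, the frequencies outside $\mathfrak M$ contribute at most $X^{o(1)}\eta^{1/2}M$. By Lemma \ref{lem:uniform} and the bound $|\widehat\phi|\ll M$, those in $\mathfrak M$ contribute $O(M^2L^{-c}\operatorname{meas}\mathfrak M)$. It therefore suffices to show that
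\begin{equation}\label{eq:meas}
\operatorname{meas}\mathfrak M\le X^{o(1)}\eta^{-4jn}M^{-1}.
\end{equation}

Let $\xi\in\mathfrak M$, and let $y$ be one of its coordinates. Let $z$ and $z'$ run over the corresponding side of $\Gamma'$, which has length $\asymp Y_a/T$. Expanding $|\Theta|^2$ and estimating the other coordinates trivially, we find that $\E_{t,t'}|\E_ze((t-t')zy)|>\eta$. Hence
\[\sum_{v\in\Z}P(v)e(vy)>\eta^2,\]
where $P$ is the distribution of $(t-t')(z-z')$.

We have $P(0)\ll1/T=o(\eta^2)$, and $P(v)\le X^{o(1)}/Y_a$ for $v\ne0$ by the divisor bound. So $\sum_{v\ne0}P(v)^2\le X^{o(1)}/Y_a$. By Parseval, $y$ is confined to a set of measure at most $X^{o(1)}\eta^{-4}/Y_a$. Multiplying over all coordinates gives \eqref{eq:meas}.
\end{proof}

\section{Sums over several free ideals}\label{sec:free}

\begin{proposition}\label{prop:I}
If $\tau$ is small enough in terms of $n$, there is $c=c(n,\tau)>0$ with the following property. Let $1\le j\le5n$ and $\N\fd\le X^\tau$. Let $X^{1/(5n)}\le M_a<M_a'\le2M_a$ for $1\le a\le j$, with $M=\prod_aM_a\le X$. Then
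\[\sum_{\substack{\fm_1,\dots,\fm_j\\M_a<\N\fm_a\le M_a'}}\chi(\fm_1\cdots\fm_j)\Psi_{\fd\fm_1\cdots\fm_j}(\alpha)\ll MX^{-c}.\]
\end{proposition}

\begin{proof}
We may assume that $\fd$ is admissible. Put $d=\N\fd$ and $Y_a=M_a^{1/n}$, and use the notation of Section \ref{sec:cover}. In this proof, the exponent in $T^{O(1)}$ depends only on $n$. In particular it does not depend on $\tau$ or on the $k_i$.

\textit{Step 1: Reduction to lines.} We split the sum according to narrow classes and write $\fm_a=\mu_a\fc_a^{-1}$ with $\mu_a\in\mathcal F$. Then $\chi(\fm_1\cdots\fm_j)$ is a function $\tilde\chi(\mu)$ of $\mu$ modulo $\Delta$.

We tile the region for $\mu_a$ by cubes of side $Y_a/Q$, where $Q$ is a small power of $X$. By Fact \ref{fact:ideals}(2), the cubes that meet the boundary contribute $O(M/Q)$, and $O(Q^{jn})$ products of cubes remain. So it suffices to prove
\[\sum_\mu\phi(\mu)\ll MX^{-c},\qquad\phi=1_{\mathcal Q}\,\tilde\chi f,\]
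with $c$ independent of $Q$. Here $f$ is given by \eqref{eq:f}, and $\mathcal Q$ is a convex set on which each $\mu_a$ is totally positive with all conjugates of size $\asymp Y_a$.

Let $\mathcal Z$ be the set of pairs $z=(\mu,\gamma)\in\cB\times\Gamma$ with $w(\mu,\gamma)\ne0$. By Proposition \ref{prop:cover}, it is enough to show that
\begin{equation}\label{eq:goal}
\sum_{z\in\mathcal Z}\big|\E_{t\in[T]}\phi(\mu+t\gamma)\big|\ll|\cB||\Gamma|X^{-c}.
\end{equation}

\textit{Step 2: The function on one line.} For $z\in\mathcal Z$, fix factorisations
\[x_i=\pi_{i,1}\cdots\pi_{i,k_i}y_i,\qquad\pi_{i,m}\in\cP_{i,m},\qquad0<\N_{E_i}y_i\ll R^{n_i}L,\]
and write $\ell_{i,m}=\N_{E_i}\pi_{i,m}$. We apply Lemma \ref{lem:line} with $q_0=\prod_i\N x_i$.

We have $\N_{E_i}x_i\ge V_i^{n_i}T^{-O(1)}$, so every conjugate of $x_i$ has absolute value at least $V_iT^{-O(1)}$. Hence, for $\omega=(a,\sigma)$, we get $|\lambda_\omega|\le T^{O(1)}Y_a/M$. It follows that $r(t)\ll T^{O(1)}/M$ whenever $\mu+t\gamma\in\mathcal Q$. For small $\tau$ this is $O(1/T)$, and we may drop the factor $e(r(t))$.

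Let $u$ be the largest divisor of $q$ that is composed of primes dividing $\Delta d\prod_i\N y_i$. Each $\ell_{i,m}$ divides $q_0/\prod_i\N y_i$ at most twice. Therefore
\[u\le\Delta^3d\prod_i(\N y_i)^3\le T^{O(1)}.\]
The remaining primes dividing $q$ are the $\ell_{i,m}$ with $\ell_{i,m}\nmid u$. So the function to be averaged over $t$ is $\vartheta_z\Phi_z$, where
\[\vartheta_z(t)=(1_{\mathcal Q}\tilde\chi)(\mu+t\gamma)\prod_{p\mid u}\varphi_p(t),\qquad\Phi_z=\prod_{\ell_{i,m}\nmid u}\varphi_{\ell_{i,m}}.\]
The function $\Phi_z$ has a bounded number of factors, each of period at most $4L^2$.

Let $i_0=(1,1,\sigma_0)$. We claim that $\varphi_\ell$ is of Kloosterman type whenever $\ell=\ell_{i_0,m}\nmid u$. Indeed, $\ell$ divides $\N_{E_{i_0}}x_{i_0}$ exactly once and divides no other $\N x_i$. The conjugates of $x_{i_0}$ correspond bijectively to the pairs $\{(1,\sigma),(1,\sigma\sigma_0)\}$. Moreover, $\ell$ is smaller than the primes $\N\gamma_a$ and coprime to the $\rho_\sigma$. So Lemma \ref{lem:line}(3b) applies.

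\textit{Step 3: Comparing lines.} We partition $\mathcal Z$ into classes according to $u$, the residues of $\mu$ and $\gamma$ modulo $u^2$, and the interval $\{t\in[T]:\mu+t\gamma\in\mathcal Q\}$. There are $h\le T^{O(1)}$ classes. By Lemma \ref{lem:line}(2), the function $\vartheta_z$ is the same for all $z$ in a class $\mathcal Z'$. Cauchy--Schwarz in $t$ thus gives
\begin{equation}\label{eq:class}
\sum_{z\in\mathcal Z'}|\E_t\vartheta_z\Phi_z|\le\Big(\sum_{z,z'\in\mathcal Z'}|\E_t\Phi_z\overline{\Phi_{z'}}|\Big)^{1/2}.
\end{equation}

Suppose that, for some $m$, the prime $\ell=\ell_{i_0,m}(z)$ does not divide $u$ and differs from $\ell_{i_0,m}(z')$. The sets $\cP_{i,m}$ have disjoint sets of norms, so $\ell$ is coprime to the periods of all other factors of $\Phi_z\overline{\Phi_{z'}}$. Since $8L^3\le T^{1/2}$, Lemma \ref{lem:vdc} gives $\E_t\Phi_z\overline{\Phi_{z'}}\ll L^{-c}$.

If there is no such $m$, then $x_{i_0}(z')$ is divisible by the product of those $\pi_{i_0,m}(z)$ whose norm does not divide $u$. This product has norm at least $V_{i_0}^{n_{i_0}}T^{-O(1)}$, which leaves $T^{O(1)}$ possible values for $x_{i_0}(z')$. We have $V_{i_0}\ge Y_1$. So by Lemma \ref{lem:forms}(1), each $z$ has at most $\varepsilon|\cB||\Gamma|$ such partners $z'$, where $\varepsilon\ll T^{O(1)}/Y_1$.

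Summing \eqref{eq:class} over the classes and applying Cauchy--Schwarz once more, we obtain the bound
\[\ll|\cB||\Gamma|\big(L^{-c/2}+(h\varepsilon)^{1/2}+T^{-1}\big)\]
for the left-hand side of \eqref{eq:goal}. As $Y_1\ge X^{1/(5n^2)}$, we have $h\varepsilon\ll1/T$ once $\tau$ is small enough in terms of $n$. This proves \eqref{eq:goal}.
\end{proof}

From now on $\tau=\tau(n)$ is fixed as in Proposition \ref{prop:I}.

\section{Equidistribution and the limit theory of prime fields}\label{sec:main}

\subsection{Sums over primes}

\begin{theorem}\label{thm:weyl}
There is $\delta=\delta(n)>0$ such that, uniformly for $\alpha\in D^{-1}\OO\setminus\Q$ with $\|\alpha\|\le X^\delta$,
\[\sum_{\N\fp\le X,\ \deg\fp=1}\chi(\fp)\Psi_\fp(\alpha)\ll_{K,\chi,D}X^{1-\delta}.\]
\end{theorem}

\begin{proof}
Let $\Lambda$ and $\mathrm{m}$ be the von Mangoldt and M\"obius functions on the ideals of $\OO$. Prime powers and primes of higher degree are negligible. By partial summation, it thus suffices to save a power of $X$ in
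\[\sum_{\N\fn\le X}\Lambda(\fn)\chi(\fn)\Psi_\fn(\alpha)\]
under Convention \ref{conv}.

Put $J=5n$, and let $\mathrm m_0$ be the restriction of $\mathrm m$ to ideals of norm at most $X^{1/J}$. The function $1_{\{\OO\}}-1*\mathrm m_0$ vanishes on these ideals, so its $J$-th convolution power vanishes for $\N\fn\le X$. Convolving with $\Lambda$ gives Heath-Brown's identity \cite{HB82}:
\[\Lambda=\sum_{l=1}^J(-1)^{l-1}\binom Jl\,\mathrm m_0^{*l}*(\log\N)*1^{*(l-1)}\qquad\text{for }\N\fn\le X.\]
Each term gives a sum over at most $2J$ ideals.

Let $\eta>0$ be small, and split the norm of each variable into ranges $(M_i,(1+X^{-\eta})M_i]$. With a total error $X^{1-\eta+o(1)}$, we may replace the logarithm by a constant on each range and keep only those boxes which lie entirely in $X^{1-\eta}\le\N\fn\le X$. There are at most $X^{2J\eta+o(1)}$ boxes. Put $\delta_0=\tau/(4J)$.

If some $M_i$ lies in $[X^{\delta_0},X^{1/J}]$, we take this variable as $\fl$ and the product of the others as $\fm$. The coefficients of $\fm$ are at most $X^{o(1)}$, and $\N\fm\ge X^{5/6}$. So Proposition \ref{prop:II} bounds the box by $X^{1-c+o(1)}$.

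Otherwise, let $\fd$ be the product of the variables with $M_i<X^{\delta_0}$. Then $\N\fd\le X^\tau$. All remaining variables have $M_i>X^{1/J}$, so they have constant coefficients, and there are between $1$ and $J$ of them. We apply Proposition \ref{prop:I} and sum trivially over the small variables. Again the box contributes at most $X^{1-c+o(1)}$.

In both cases $c$ depends only on $n$. Choosing $\eta$ small in terms of $c$ completes the proof.
\end{proof}

\begin{theorem}\label{thm:equi}
Let $1,\alpha_1,\dots,\alpha_{n-1}$ be a basis of $K/\Q$, let $K'/K$ be a finite abelian extension, and let $\sigma\in\mathrm{Gal}(K'/K)$. Let $\fp$ run over the primes of degree one with $\N\fp\le X$ and Frobenius element $\sigma$. Then the points $(\Psi_\fp(\alpha_i))_i$ have discrepancy $O(X^{-\delta'})$ in $(S^1)^{n-1}$, for some $\delta'=\delta'(n)>0$.
\end{theorem}

\begin{proof}
There are $\gg X/\log X$ such primes. By Artin reciprocity, the condition on the Frobenius element is a finite linear combination of ray class characters. For nonzero $h\in\Z^{n-1}$, the number $\alpha=\sum_ih_i\alpha_i$ is irrational, and $\prod_i\Psi_\fp(\alpha_i)^{h_i}=\Psi_\fp(\alpha)$. We apply Theorem \ref{thm:weyl} for $|h|\le X^{\delta/2}$ and conclude by the Erd\H{o}s--Tur\'an--Koksma inequality \cite[Chapter 2]{KN}.
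\end{proof}

\begin{corollary}\label{cor:poly}
Let $f\in\Z[x]$ be irreducible of degree $n$ with Galois group of exponent $2$. Then the points $(\nu/p,\dots,\nu^{n-1}/p)$, with $p$ prime and $\nu$ a root of $f$ modulo $p$, are equidistributed modulo $1$. If $d_1,\dots,d_r\in\Z$ are independent modulo squares, then so are the points $(\nu_1/p,\dots,\nu_r/p)$ with $\nu_i^2\equiv d_i\pmod p$.
\end{corollary}

\begin{proof}
The Galois group is abelian, so a root $\alpha$ of $f$ generates the splitting field $K$. For large $p$, the roots of $f$ modulo $p$ are the reductions of $\alpha$ at the primes of degree one above $p$. Apply Theorem \ref{thm:equi} to the powers of $\alpha$. For the second statement, apply it to a basis of $\Q(\sqrt{d_1},\dots,\sqrt{d_r})$ that contains $1$ and the $\sqrt{d_i}$.
\end{proof}

\subsection{Prime fields with the standard character}
We recall from \cite{Lud} that a model $(\mathcal M,\sigma,\Psi)$ of $\ACFA$ is an existentially closed difference field of characteristic $0$, with a generic additive character $\Psi$ on $\mathrm{Fix}(\sigma)$. The predicate $\Psi$ is $0$ outside the fixed field. Ultraproducts are taken in the sense of continuous logic, along nonprincipal ultrafilters on the primes.

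\begin{definition}\label{def:SP}
The scheme $\SP$ states, for every $k\ge1$: if $\sigma^{-1}$ raises the $k$-th roots of unity to the power $a$, then $\Psi(-1/k)=e(a/k)$.
\end{definition}

If $ap\equiv1\pmod k$, then $-1/k\equiv(ap-1)/k\pmod p$, so that
\begin{equation}\label{eq:SP}
\Psi_p(-1/k)=e\Big(\frac ak-\frac1{kp}\Big).
\end{equation}
Together with \cite[Section 3.2]{Lud}, this shows that every ultraproduct of the structures $(\overline\F_p,\mathrm{Frob}_p,\Psi_p)$ is a model of $\ACFA+\SP$. The conjectured converse is that, for every model of this theory, the substructure $\overline\Q$ embeds into such an ultraproduct.

\begin{theorem}\label{thm:model}
Let $(\mathcal M,\sigma,\Psi)\models\ACFA+\SP$, and let $L\subseteq\mathcal M$ be a Galois extension of $\Q$ with $L\cap\mathrm{Fix}(\sigma)\subseteq\Q^{(2)}$. Then $(L,\sigma,\Psi)$ embeds into an ultraproduct of the structures $(\overline\F_p,\mathrm{Frob}_p,\Psi_p)$.
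\end{theorem}

\begin{proof}
Enumerate $L\cap\mathrm{Fix}(\sigma)$ as $a_1,a_2,\dots$. Write $L$ as an increasing union of finite Galois extensions $L_m$ of $\Q$ with $a_1,\dots,a_m\in L_m$. The field $K_m=L_m\cap\mathrm{Fix}(\sigma)$ is multiquadratic or equal to $\Q$, and $L_m/K_m$ is cyclic.

Choose $k\ge1$ and a basis $1,\beta_1,\beta_2,\dots$ of $K_m$ such that $a_1,\dots,a_m$ are integral combinations of $1/k$ and the $\beta_i$. Let $\zeta_k\in\mathcal M$ be a primitive $k$-th root of unity. The extension $L_m(\zeta_k)/K_m$ is abelian, and $\sigma$ restricts to an element of its Galois group.

By Theorem \ref{thm:equi}, or by the \v{C}ebotarev theorem if $K_m=\Q$, there are arbitrarily large primes $\fp$ of $K_m$ of degree one with this Frobenius element and with all $\Psi_\fp(\beta_i)$ arbitrarily close to $\Psi(\beta_i)$. By $\SP$ and \eqref{eq:SP}, the value $\Psi_\fp(1/k)$ is then close to $\Psi(1/k)$ as well. So we can choose such primes $\fp_m$, with strictly increasing norms $p_m$, for which
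\[|\Psi_{\fp_m}(a_l)-\Psi(a_l)|<1/m\qquad(l\le m).\]

Choose a prime of $L_m$ above $\fp_m$ and embed its residue field into $\overline\F_{p_m}$. Every nonzero element of $L$ is a unit at these primes for large $m$. Reduction therefore defines a field embedding of $L$ into any nonprincipal ultraproduct of the $\overline\F_{p_m}$. It carries $\sigma$ to the Frobenius, and by construction it preserves $\Psi$.
\end{proof}

\begin{corollary}
Let $\psi$ be a sentence in which every quantifier is restricted to the roots of a nonzero polynomial over $\Q$ that splits in $\Q^{(2)}$. Then $\psi$ takes the same set of values in the models of $\ACFA+\SP$ as in the ultraproducts of the structures $(\overline\F_p,\mathrm{Frob}_p,\Psi_p)$.
\end{corollary}

\begin{proof}
The value of $\psi$ depends only on the substructure $\Q^{(2)}$. Apply Theorem \ref{thm:model} with $L=\Q^{(2)}$.
\end{proof}

\section{Further remarks and questions}\label{sec:remarks}

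\subsection{Other Galois groups}
The hypothesis on the Galois group is essential only in Section \ref{sec:cover}, for the forms $\mu\,\sigma\gamma-\gamma\,\sigma\mu$. If $\sigma$ is an involution, such a form takes its values, for fixed $\gamma$, in a fixed lattice which is a module over the integers of $K^\sigma$. Moreover, different involutions give different kernels.

If $\sigma$ has larger order, the values lie in a subspace that varies with $\gamma$, and Lemma \ref{lem:forms} fails. For $\sigma$ of order $5$, the forms attached to $\sigma$ and $\sigma^2$ even have the same kernel. Can lines with smooth discriminant cover a box evenly in every Galois number field? By the shape of our argument, this is the main obstacle to proving that the roots of an arbitrary irreducible polynomial of degree at least $2$ are dense modulo primes.

\subsection{Non-abelian conditions}
Theorem \ref{thm:equi} prescribes the Frobenius element only in abelian extensions of $K$. It would be interesting to know whether the values of $\Psi_p$ on $\Q^{(2)}$ are, apart from $\SP$, independent of the action of Frobenius on all of $\overline\Q$. Already for a single square root, this seems to require sums twisted by coefficients of Artin $L$-functions.

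\section{Appendix: Short sums with factorable period}

We prove Lemma \ref{lem:vdc}. The only deep input is the following.

\begin{fact}\label{fact:weil}(Weil \cite{Weil}.)
Let $R\in\F_p(t)$ vanish at infinity and have exactly $k\ge1$ poles, all simple. Then $|\sum_te(R(t)/p)|\le2k\sqrt p$, where $t$ runs over the elements of $\F_p$ that are not poles.
\end{fact}

\begin{proof}[Proof of Lemma \ref{lem:vdc}]
We replace $t$ by $t+\sum_lq_lh_l$ and average over $h\in[m]^s$. This costs $O(T^{-1/2})$. For fixed $t$, the factor $\psi_l$ is now independent of $h_l$. Each $q_lh_l$ runs over all residues modulo $m$. So by Fact \ref{fact:box} and the Chinese remainder theorem, the $2^s$-th power of the absolute value of the average over $h$ is at most
\[\prod_{p\mid m}\ \E_{x\in\F_p,\ y\in\F_p^s}\prod_{\epsilon\in\{0,1\}^s}\mathcal C^{|\epsilon|}\varphi_p(x+\epsilon\cdot y).\]

Fix $p$, and let $R$ be the rational function attached to $\varphi_p$, with distinct poles $r_i$. For all but a proportion $O(1/p)$ of the $y$, the elements $r_i-\epsilon\cdot y$ are pairwise distinct. For these $y$, the function $\sum_\epsilon(-1)^{|\epsilon|}R(x+\epsilon\cdot y)$ is nonzero and has only simple poles. By Fact \ref{fact:weil}, the average over $x$ is then $O(p^{-1/2})$.

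Hence each factor is at most $Cp^{-1/2}$, where $C$ depends only on $s$ and $n$. The product is $O(m^{-1/4})$, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J.~Ax. The elementary theory of finite fields. \textit{Ann. of Math.} 88 (1968), 239--271.

\bibitem{Bre} R.~de la Bret\`eche. Plus grand facteur premier de valeurs de polyn\^omes aux entiers. \textit{Acta Arith.} 169 (2015), 221--250.

\bibitem{Dar} C.~Dartyge. Le probl\`eme de Tch\'ebychev pour le douzi\`eme polyn\^ome cyclotomique. \textit{Proc. London Math. Soc.} 111 (2015), 1--62.

\bibitem{DM} C.~Dartyge and J.~Maynard. On the largest prime factor of quartic polynomial values: the cyclic and dihedral cases. arXiv:2212.03381.

\bibitem{DFI} W.~Duke, J.~B. Friedlander and H.~Iwaniec. Equidistribution of roots of a quadratic congruence to prime moduli. \textit{Ann. of Math.} 141 (1995), 423--441.

\bibitem{Erm} I.~Ermoshin. The largest prime factor of an irreducible cubic polynomial. arXiv:2602.03642.

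\bibitem{Gow} W.~T. Gowers. Hypergraph regularity and the multidimensional Szemer\'edi theorem. \textit{Ann. of Math.} 166 (2007), 897--946.

\bibitem{GT} B.~Green and T.~Tao. Linear equations in primes. \textit{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem{HB82} D.~R. Heath-Brown. Prime numbers in short intervals and a generalized Vaughan identity. \textit{Canad. J. Math.} 34 (1982), 1365--1377.

\bibitem{HB01} D.~R. Heath-Brown. The largest prime factor of $X^3+2$. \textit{Proc. London Math. Soc.} 82 (2001), 554--596.

\bibitem{H64} C.~Hooley. On the distribution of the roots of polynomial congruences. \textit{Mathematika} 11 (1964), 39--49.

\bibitem{H78} C.~Hooley. On the greatest prime factor of a cubic polynomial. \textit{J. Reine Angew. Math.} 303/304 (1978), 21--50.

\bibitem{Hr} E.~Hrushovski. Ax's theorem with an additive character. arXiv:1911.01096.

\bibitem{Kar} A.~A. Karatsuba. Analogues of Kloosterman sums. \textit{Izv. Math.} 59 (1995), 971--981.

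\bibitem{KS} E.~Kowalski and K.~Soundararajan. Equidistribution from the Chinese Remainder Theorem. \textit{Adv. Math.} 385 (2021); arXiv:2003.12965.

\bibitem{KN} L.~Kuipers and H.~Niederreiter. \textit{Uniform distribution of sequences}. Wiley, 1974.

\bibitem{Lang} S.~Lang. \textit{Algebraic number theory}. Second edition, Springer, 1994.

\bibitem{Lud} S.~M. Ludwig. Model theory of difference fields with an additive character on the fixed field. arXiv:2512.10583.

\bibitem{Toth} \'A.~T\'oth. Roots of quadratic congruences. \textit{Int. Math. Res. Not.} 2000, no.~14, 719--739.

\bibitem{Weil} A.~Weil. On some exponential sums. \textit{Proc. Nat. Acad. Sci. USA} 34 (1948), 204--207.

\end{thebibliography}

\end{document}
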